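\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sech}{sech}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1 \rangle}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}

\numberwithin{equation}{section}

\begin{document}

\title[Solutions of KdV without conditions at infinity]{Solutions of KdV without conditions at infinity:\\ uniqueness and its limits}
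\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a real solution of the Korteweg--de Vries equation on a strip $I\times\R$, with $I$ open, is determined by its value at any one time. Nothing is assumed about its behaviour as $|x|\to\infty$. Locally, we ask only that it be square integrable and have a bounded primitive. In particular, the theorem of Chapouto, Killip, and Vi\c{s}an on bounded solutions holds for all locally bounded ones. When the data are prescribed at the left endpoint of $I$, uniqueness holds provided the initial Schr\"odinger operator is limit point at $+\infty$. Neither hypothesis can be dropped. We construct smooth data of size $O(|x|^{2+\eps})$ with a continuum of smooth solutions. We also construct a nonzero distributional solution in $L^2_{t,x}$ with zero initial data whose primitive lies in $C_tL^p_x$ for every $p<\infty$.
\end{abstract}

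\maketitle

\section{Introduction}

The Korteweg--de Vries equation
\begin{equation}\label{kdv}\tag{KdV}
\tfrac{d}{dt} q = -q''' + 3(q^2)'
\end{equation}
governs a real-valued function on the line; a prime will always mean a derivative in $x$. This paper asks what must be known about a solution in order that its value at one time determine it.

Chapouto, Killip, and Vi\c{s}an \cite{CKV} proved that boundedness is enough: two solutions in $L^\infty(I\times\R)$ that agree at one time agree throughout the open interval $I$. There is good reason to expect that some restriction of this kind is needed. The Airy equation $\partial_tq=-q'''$ has nonzero smooth solutions on $\R^2$ that vanish for $t\leq0$. Starting from these, Cohen and Kappeler \cite{CK} built nonzero smooth solutions of \eqref{kdv} with zero initial data. Their solutions, however, live on a region of the form $\{0<t<H(x)\}$ rather than on a strip. We will show that on a strip, the nonlinear equation needs no condition at spatial infinity at all.

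We work with the largest class of functions for which both sides of \eqref{kdv} are defined as distributions in the ordinary way.

\begin{definition}\label{D:sol}
Let $I\subseteq\R$ be an interval, not necessarily open. A real function $q$ that is square integrable on compact subsets of $I\times\R$ is a \emph{distributional solution} on $I$ if the distributions $q(t)$, a priori defined for almost every $t$, extend to all $t\in I$ in such a way that
\begin{equation}\label{dsol}
\jb{q(t)-q(s),\theta}=\int_s^t\!\!\int q\theta'''-3q^2\theta'\,dx\,d\tau\qtq{for all} s,t\in I,\ \theta\in C^\infty_c(\R).
\end{equation}
The solution is \emph{tame} if it has a spatial primitive that is bounded on compact subsets of $I\times\R$.
\end{definition}

When $I$ is open, \eqref{dsol} just says that \eqref{kdv} holds in the sense of spacetime distributions and that $q(t)$ denotes the weakly continuous representative. Tameness is a purely local condition. It holds for classical solutions, for locally bounded solutions, and for solutions that are locally in $L^\infty_tL^2_x$. More generally, it holds for distributional solutions that are locally in $L^\infty_tL^1_x$, or locally in $L^\infty_tH^s_x$ with $s>-\frac12$.

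\begin{theorem}\label{T:open}
A tame solution of \eqref{kdv} on an open interval $I$ is determined by its value at any one time. That is, if two such solutions satisfy $q_1(t_0)=q_2(t_0)$ for some $t_0\in I$, then $q_1=q_2$.
\end{theorem}

The initial value problem proper, in which the data are given at an endpoint, is more delicate. We say that a potential $q_0$ is \emph{limit point at $+\infty$} if for each $z\in\C\setminus\R$, the equation
\begin{equation}\label{schr}
-\psi''+q_0\psi=z\psi
\end{equation}
has a solution that is not in $L^2(0,\infty)$. Otherwise it is \emph{limit circle} there. The same terms are used at $-\infty$. The meaning of \eqref{schr} for distributional potentials is recalled in Section~\ref{S:lax}; see \cite{EGNT} for the general theory. Bounded potentials are limit point at $+\infty$. So is any continuous $q_0$ with $q_0(x)\geq-C(1+x^2)$ for $x>0$; see \cite[Ch.~9, \S2]{CL}.

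\begin{theorem}\label{T:forward}
Let $q_1$ and $q_2$ be tame solutions of \eqref{kdv} on $[0,T]$ with the same initial data $q_0$. If $q_0$ is limit point at $+\infty$, then $q_1=q_2$.
\end{theorem}

The hypothesis here concerns only the data, not the solutions. Theorem~\ref{T:open} follows from Theorem~\ref{T:forward} because a tame solution becomes limit point at $+\infty$ instantly; see Proposition~\ref{P:LP}.

It is asked in the introduction of \cite{CKV} what must be assumed to ensure that decaying data yield decaying solutions, and periodic data periodic ones. The answer is that tameness suffices. Indeed, for $q_0$ in $L^2(\R)$ or $L^2(\R/\Z)$, the global solution of Bourgain \cite{Bourgain} is tame, and so by our results it is the only tame solution on any $[0,T]$. In particular, a smooth solution on a strip that starts from zero stays zero. Likewise, the loss of almost periodicity found in \cite{CKV} cannot be avoided by passing to an unbounded tame solution.

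Let us compare with earlier work. Uniqueness in $C_tL^2_x$ was proved by Zhou \cite{Zhou} on the line and by Babin, Ilyin, and Titi \cite{BIT} on the circle. For certain almost periodic data, uniqueness among solutions with bounded derivatives was obtained in \cite{BDGL,LY}. All of these uniqueness statements for \eqref{kdv}, as well as that of \cite{CKV}, are special cases of our results. Unbounded solutions have been constructed by many authors, for example in \cite{BS,KKZ,Menikoff}. The uniqueness statements that we know of for such solutions impose growth conditions on the competitors, which we now see to be unnecessary. For the Toda lattice, Zhang \cite{Zhang} has recently proved uniqueness of global solutions by a different method, based on exponential moments of spectral measures.

The proof in \cite{CKV} applies Gronwall's inequality to a distance built from diagonal Green's functions, and the growth rate there depends on the size of the solution. We argue differently. Let $\psi$ solve both equations of the Lax pair at a nonreal energy $z$, and put $N=\Im(\bar\psi\psi')/\Im z$. For smooth solutions one finds
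\begin{equation}\label{micro}
N'=-|\psi|^2\qtq{and}\partial_tN+N'''-6(\Re z)N'=-6|\psi'|^2 .
\end{equation}
The potential does not appear in these identities. The second one yields a monotonicity formula in the manner of Kato \cite{Kato}. What is unusual is that the weight may be taken to have \emph{compact support}, so that the behaviour of $q$ at infinity plays no role. As the sign of $N$ characterizes Weyl solutions, it follows that the flow transports them. This last fact is well known for bounded classical solutions; see \cite{BDGL,EGT,LY,Rybkin}. From there we conclude with a Phragm\'en--Lindel\"of argument modelled on Bennewitz's proof \cite{Bennewitz} of the Borg--Marchenko theorem.

The strongest statement one could hope for is that \emph{every} distributional solution is determined by its initial data. Our theorems fall short of this by two hypotheses. The remainder of the paper shows that neither can be removed. We begin with the limit point condition.

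\begin{theorem}\label{T:LC}
For each $\eps>0$ there is a smooth function $q_0$ with
\[
-C\jb{x}^{2+\eps}\leq q_0(x)\leq0
\]
that is the initial data of a continuum of solutions to \eqref{kdv} in $C^\infty([0,\infty)\times\R)$. No two of these solutions agree at any positive time.
\end{theorem}

Thus the exponent in the sufficient condition $q_0\geq-C(1+x^2)$ is optimal. As in \cite{CK}, we feed non-unique solutions of the Airy equation into the Marchenko equation. The examples in \cite{CK} are defined on the region described above and on a quadrant. We obtain solutions on the whole half-plane by adding a large positive solitonic part to the Marchenko kernel.

Tameness is also needed, and it is sharp in the Lebesgue scale for the primitive.

\begin{theorem}\label{T:wild}
There are $T>0$ and a distributional solution $q\in L^2((-\infty,T]\times\R)$ of \eqref{kdv} such that $q(t)=0$ for $t\leq0$, but $q(T)\neq0$. Moreover, $q=Q'$ with $Q\in C((-\infty,T];L^p(\R))$ for every $1\leq p<\infty$. In particular, $q\in C_tH^{-1}(\R)$.
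\end{theorem}

Rough non-unique solutions of the periodic problem were constructed by Christ \cite{Christ}, and recently by Gismondi, Ma, Pathak, and Radu \cite{GMPR}. In both works the nonlinearity is interpreted in an extended sense. In Theorem~\ref{T:wild}, $q^2$ is an integrable function. Our solution has the continuity and the spacetime integrability enjoyed by the $H^{-1}$ solutions of Killip and Vi\c{s}an \cite{KV}, and so these properties and the equation do not characterize their flow. By contrast, Ouyang \cite{Ouyang} has proved uniqueness in $C_tH^{-1}(\R)$ for the green solutions introduced in \cite{KMV}; consequently, our solution is not one of those.

Two questions are not settled here. We do not know whether distributional solutions in $L^\infty_tH^s_x$ are unique for $-1<s\leq-\frac12$. Nor do we know whether every limit circle datum that admits one solution admits several.

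\section{The Lax pair}\label{S:lax}

Throughout this section, $q$ is a tame solution on $[0,T]$, and implicit constants may depend on $q$ and $T$. We fix a non-negative $\varphi\in C_c^\infty(-1,1)$ with $\int\varphi=1$ and write $\varphi_\eps(x)=\eps^{-1}\varphi(x/\eps)$.

We first select a primitive. Let $\widetilde Q(t)$ be the primitive of $q(t)$ with $\jb{\widetilde Q(t),\varphi}=0$. For each $R$, tameness bounds $\widetilde Q(t)$ in $L^\infty(-R,R)$ uniformly for almost all $t$. By weak continuity, the bound holds for all $t$. Put
\[
Q(t)=\widetilde Q(t)+\int_0^t\!\!\int 3q^2\varphi-q\varphi''\,dx\,d\tau .
\]
Then $Q$ is bounded on compact sets, $Q(0)$ depends only on $q(0)$, and
\begin{equation}\label{pkdv}
\jb{Q(t)-Q(s),\theta}=\int_s^t\!\!\int 3q^2\theta-q\theta''\,dx\,d\tau\qtq{for all}\theta\in C_c^\infty(\R).
\end{equation}
Indeed, \eqref{pkdv} holds for $\theta=\varphi$ by construction, and for $\theta$ of mean zero by \eqref{dsol}.

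Introduce the matrices
\[
A=\begin{pmatrix}Q&1\\-z-Q^2&-Q\end{pmatrix},\qquad S=\begin{pmatrix}1&0\\-2Q&-1\end{pmatrix},\qquad P=\begin{pmatrix}0&0\\1&0\end{pmatrix}.
\]
As usual for distributional potentials, the equation $-\psi''+q(t)\psi=z\psi$ means that the column vector $Y=(\psi,\psi^{[1]})$, where $\psi^{[1]}=\psi'-Q\psi$, is locally absolutely continuous and solves $Y'=AY$. For almost every $t$ we have $q(t)\in L^2_\loc$. In that case $\psi\in H^2_\loc$ and the equation holds in the ordinary sense.

\begin{proposition}\label{P:lax}
There is a function $\Phi:[0,T]\times\R\times\C\to SL(2,\C)$ with the following properties.\\[1mm]
{\rm(i)} $\Phi'=A\Phi$ for every $t$ and $z$, and $\Phi(0,0;z)$ is the identity.\\[1mm]
{\rm(ii)} $\Phi(t,x;z)$ is entire in $z$, real for real $z$, and $|\Phi(t,x;z)|\leq\exp(C_R\jb{z}^3)$ for $|x|\leq R$.\\[1mm]
{\rm(iii)} For each $\xi\in\C^2$, the first component $\psi$ of $\Phi\xi$ satisfies
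\begin{equation}\label{lax t}
\int[\psi(t)-\psi(s)]\theta\,dx=\int_s^t\!\!\int (q-z)\psi\theta'+3(q+z)\psi'\theta\,dx\,d\tau
\end{equation}
for all $s,t\in[0,T]$ and $\theta\in C_c^\infty(\R)$.
\end{proposition}

Note that \eqref{lax t} is the weak form of $\partial_t\psi=-\psi'''+3(q+z)\psi'$.

\begin{proof}
As in \cite{CKV}, we mollify and regard the error as a forcing term. For $0<\eps\leq1$ let $Q_\eps=\varphi_\eps*Q$ and $q_\eps=Q_\eps'$, with convolution in $x$ only. By \eqref{pkdv}, $Q_\eps$ and its spatial derivatives are absolutely continuous in $t$, and
\[
\partial_tQ_\eps=-q_\eps''+3q_\eps^2+3E_\eps,\qtq{where}E_\eps=\varphi_\eps*(q^2)-q_\eps^2 .
\]
On each set $[0,T]\times[-R,R]$ we have $q_\eps\to q$ in $L^2$ and so $E_\eps\to0$ in $L^1$. For \emph{every} $t$, we have $Q_\eps(t)\to Q(t)$ almost everywhere, with locally uniform bounds. Matrices formed from $Q_\eps$ will carry a subscript $\eps$.

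For $Q$ smooth in $x$, define
\[
B=(2q+4z)A-q'S+(4zq-q^2)P .
\]
The relations $A'=qS$, $S'=-2qP$, $[A,P]=S$, and $[A,S]=-2A-4zP$ give $B'-[A,B]=(3q^2-q'')S$. As $\partial_tA=(\partial_tQ)S$, we obtain
\begin{equation}\label{curv}
\partial_tA_\eps-B_\eps'+[A_\eps,B_\eps]=3E_\eps S_\eps .
\end{equation}

Let $U_\eps$ solve $U_\eps'=A_\eps U_\eps$ with $U_\eps(t,0)=1$, and define $U$ in the same way from $A$. For each $t$, we have $U_\eps(t)\to U(t)$ locally uniformly in $x$. Moreover, if $\Lambda\geq1$ and $|z|\leq\Lambda$, then
\begin{equation}\label{U bound}
|U_\eps(t,x)-1|\leq e^{C_R\Lambda|x|}-1\qtq{for}|x|\leq R.
\end{equation}
Define $\Phi_\eps(t,x)=U_\eps(t,x)\Phi_\eps(t,0)$, where $\Phi_\eps(t,0)$ solves
\[
\partial_t\Phi_\eps(t,0)=B_\eps(t,0)\Phi_\eps(t,0)\qtq{with}\Phi_\eps(0,0)=1.
\]
This function is entire in $z$ and real for real $z$. It has determinant one, since $A_\eps$ and $B_\eps$ are traceless.

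By \eqref{curv}, the function $Z=\partial_t\Phi_\eps-B_\eps\Phi_\eps$ solves $Z'=A_\eps Z+3E_\eps S_\eps\Phi_\eps$, and it vanishes at $x=0$. Hence
\[
Z=\Xi_\eps\,\Phi_\eps(t,0),\qtq{where}\Xi_\eps(t,x)=3U_\eps(t,x)\int_0^xE_\eps U_\eps^{-1}S_\eps U_\eps\,dy .
\]
Because $Q$ is locally bounded, $\Xi_\eps\to0$ in $L^1_tL^\infty_x([0,T]\times[-R,R])$ for each $z$. Now pair with $\theta\in C^\infty_c(\R)$ and integrate by parts in the term containing $q_\eps'$. This gives
\begin{equation}\label{avg}
\frac{d}{dt}\int\theta\Phi_\eps\,dx=\int\bigl(B_\eps^\theta U_\eps+\theta\,\Xi_\eps\bigr)dx\;\Phi_\eps(t,0),
\end{equation}
where
\[
B^\theta=\theta\bigl[(2q+4z)A+qSA+(4zq-3q^2)P\bigr]+\theta'qS .
\]
No derivative of $q$ remains, and so $B^\theta_\eps\to B^\theta$ in $L^1_{t,x}$.

To control $\Phi_\eps$, let $|z|\leq\Lambda$ and take $\theta=\varphi_\ell$, where $\ell$ is a small constant multiple of $1/\Lambda$. By \eqref{U bound}, we can arrange that $|U_\eps-1|\leq\frac12$ on $\supp\theta$. Then $M_\eps(t)=\int\theta U_\eps\,dx$ satisfies $|M_\eps^{-1}|\leq2$. By \eqref{avg}, the matrix $D_\eps(t)=M_\eps(t)\Phi_\eps(t,0)$ solves
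\[
\tfrac{d}{dt}D_\eps=\Gamma_\eps D_\eps,\qtq{where}\Gamma_\eps=\int\bigl(B_\eps^\theta U_\eps+\theta\,\Xi_\eps\bigr)dx\;M_\eps^{-1}.
\]
On $\supp\theta$ we have $|B_\eps^\theta|\les\Lambda^3(1+q_\eps^2)$ and $|\Xi_\eps|\les\|E_\eps(t)\|_{L^1(-1,1)}$. Thus $\|\Gamma_\eps\|_{L^1(0,T)}\les\Lambda^3$ uniformly in $\eps$. The convergence properties recorded above show that $\Gamma_\eps$ converges in $L^1(0,T)$ and that $D_\eps(0)=M_\eps(0)$ converges.

It follows that $\Phi_\eps=U_\eps M_\eps^{-1}D_\eps$ is bounded by $\exp(C_R\Lambda^3)$ for $|x|\leq R$, and that it converges for every $(t,x,z)$. The limit $\Phi(t,x)=U(t,x)\Phi(t,0)$ satisfies (i), and by Vitali's theorem it satisfies (ii).

Finally, integrate \eqref{avg} in time, for general $\theta$, and let $\eps\to0$. The first component of $B^\theta\Phi\xi$ is $(3q+4z)\psi'\theta+q\psi\theta'$. This differs from the integrand in \eqref{lax t} by $z(\psi\theta)'$, which proves (iii).
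\end{proof}

We call the functions $\psi$ in (iii), with $\xi\neq0$, \emph{Lax solutions}. On compact sets, $\psi$ and $\psi'$ are bounded and $\psi''=(q-z)\psi$ belongs to $L^2_{t,x}$. By \eqref{lax t}, we also have $\partial_t\psi\in L^2_tH^{-1}_\loc$, with
\begin{equation}\label{pairing}
\jb{\partial_t\psi,\phi}=\int(q-z)\psi\phi'+3(q+z)\psi'\phi\,dx
\end{equation}
for compactly supported $\phi\in H^1$. This pairing is bilinear.

This regularity is enough for the chain rule. The functions $\varphi_\delta*\psi$ are smooth in $x$ and absolutely continuous in $t$. As $\delta\to0$, they converge to $\psi$ locally uniformly (so $\psi$ is continuous), in $L^2_tH^2_\loc$, and in $H^1_\loc$ at each fixed time. Their time derivatives converge in $L^2_tH^{-1}_\loc$. Applying the chain rule to $\varphi_\delta*\psi$ and passing to the limit, we obtain two identities, valid between any two times. First, if $w(t,x)$ is real, $C^2$, and compactly supported in $x$, then
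\begin{equation}\label{chain1}
\Bigl[\Im\int\bar\psi\psi'w\,dx\Bigr]_s^t=\Im\int_s^t\Bigl\{\int\bar\psi\psi'\,\partial_tw\,dx-\jb{\partial_t\psi,\,2\bar\psi'w+\bar\psi w'}\Bigr\}d\tau .
\end{equation}
Second, if $\psi$ has no zeros and $\theta\in C_c^\infty(\R)$ is real, then
\begin{equation}\label{chain2}
\Bigl[\int\theta\log|\psi|\,dx\Bigr]_s^t=\Re\int_s^t\jb{\partial_t\psi,\theta/\psi}\,d\tau .
\end{equation}

Given a Lax solution with $z\notin\R$, we define
\[
N(t,x)=\frac{\Im(\bar\psi\psi^{[1]})}{\Im z}=\frac{\Im(\bar\psi\psi')}{\Im z}.
\]
The equation $Y'=AY$ gives $N'=-|\psi|^2$. Since $Y$ never vanishes, $\psi(t,\cdot)$ cannot vanish on an interval. Hence $N$ is strictly decreasing in $x$ at every time.

We now come to the monotonicity formula. Let
\[
\zeta(x)=\begin{cases}\cos^2x&\text{if }|x|\leq\frac\pi2,\\0&\text{otherwise,}\end{cases}\qquad\zeta_a(t,x)=\zeta(x-a-ct),\qquad c=8-6\Re z .
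\]

\begin{proposition}\label{P:mono}
Let $\psi$ be a Lax solution with $z\notin\R$. For each $a\in\R$, the quantity $\M_a(t)=\int N\zeta_a^2\,dx$ satisfies
\begin{equation}\label{mono}
\M_a(s)-\M_a(t)=6\int_s^t\!\!\int\bigl|(\zeta_a\psi)'\bigr|^2\,dx\,d\tau\qtq{for all}0\leq s\leq t\leq T.
\end{equation}
\end{proposition}

\begin{proof}
We use \eqref{chain1} with $w=\zeta_a^2$. Put $\phi=2\bar\psi'w+\bar\psi w'$. At almost every time,
\[
\phi'=2(q-\bar z)\bar\psi w+3\bar\psi'w'+\bar\psi w'',
\]
and so the integrand in \eqref{pairing} equals
\[
2|q-z|^2|\psi|^2w+(q-z)|\psi|^2w''+6(q+z)|\psi'|^2w+6\bigl[q\Re(\bar\psi\psi')+iz\Im(\bar\psi\psi')\bigr]w' .
\]
Every term containing $q$ is real. Therefore
\[
\frac{\Im\jb{\partial_t\psi,\phi}}{\Im z}=\int-|\psi|^2w''+6|\psi'|^2w+6(\Re z)Nw'\,dx .
\]
Using also $\partial_tw=-cw'$ and $\int Nw'\,dx=\int|\psi|^2w\,dx$, we find that
\[
\tfrac{d}{dt}\M_a=\int|\psi|^2(w''-8w)-6|\psi'|^2w\,dx .
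\]
The function $\zeta\in W^{2,\infty}$ satisfies $(\zeta')^2-2\zeta\zeta''=4\zeta^2$, which says precisely that $w''-8w=6\zeta_a\zeta_a''$. On the other hand, integration by parts gives
\[
\int|(\zeta_a\psi)'|^2\,dx=\int\zeta_a^2|\psi'|^2-\zeta_a\zeta_a''|\psi|^2\,dx .
\]
Combining the last two displays yields \eqref{mono}.
\end{proof}

\section{Uniqueness}

This section contains the proofs of Theorems~\ref{T:open} and~\ref{T:forward}. Until we reach them, $q$ remains a tame solution on $[0,T]$ and $z\notin\R$.

We say that a Lax solution is a \emph{right Weyl solution at time $t$} if $N(t,x)>0$ for all $x$, and a \emph{left Weyl solution at time $t$} if $N(t,x)<0$ for all $x$. In either case, $\psi(t,\cdot)$ has no zeros.

\begin{lemma}\label{L:weyl}
{\rm(i)} At each time there exist both a right and a left Weyl solution.\\[1mm]
{\rm(ii)} A right Weyl solution at time $t$ is one at all earlier times. A left Weyl solution at time $t$ is one at all later times.\\[1mm]
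{\rm(iii)} If $q(t)$ is limit point at $+\infty$, then any two right Weyl solutions at time $t$ are proportional.
\end{lemma}

\begin{proof}
For each $n\geq1$, choose a unit vector $\xi_n\in\C^2$ whose Lax solution vanishes at $(t,n)$. The corresponding $N(t,x)$ is non-negative for $x\leq n$. A subsequential limit of the $\xi_n$ gives a Lax solution with $N(t,\cdot)\geq0$, and then $N(t,\cdot)>0$ by strict monotonicity. Using $-n$ in place of $n$ gives a left Weyl solution. This proves (i).

As $N$ is strictly decreasing in $x$, it is everywhere positive at time $t$ if and only if $\M_a(t)>0$ for all $a$. Similarly, it is everywhere negative if and only if $\M_a(t)<0$ for all $a$. Thus (ii) follows from Proposition~\ref{P:mono}.

A right Weyl solution obeys $\int_0^\infty|\psi(t,x)|^2\,dx\leq N(t,0)$. In the limit point case, the solutions in $L^2(0,\infty)$ form a space of dimension at most one. This proves (iii).
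\end{proof}

So far we have used only the sign of the right-hand side of \eqref{mono}. Its size carries further information.

\begin{proposition}\label{P:LP}
The potential $q(t)$ is limit point at $+\infty$ for every $t\in(0,T]$, and limit point at $-\infty$ for every $t\in[0,T)$.
\end{proposition}

In particular, data that are limit circle at $-\infty$ admit no tame solution on any interval $[0,T]$.

\begin{proof}
The symmetry $q(t,x)\mapsto q(T-t,-x)$ reduces matters to the first claim. Suppose that for some $t_1\in(0,T]$ and $z\notin\R$, every solution of the Schr\"odinger equation at time $t_1$ lies in $L^2(0,\infty)$.

Let $\psi$ be any Lax solution. Then $N(t_1,\cdot)$ is bounded below, and so $\M_a(t_1)\geq-C$ uniformly in $a$. Moreover,
\begin{equation}\label{da}
\partial_a\M_a(t)=-\int|\zeta_a\psi|^2\,dx .
\end{equation}
Thus $\M_a(t)$ is non-increasing in both $a$ and $t$. It follows that
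\[
-C\leq\M_a(t)\leq\M_0(0)\qtq{for all}a\geq0\qtq{and}0\leq t\leq t_1.
\]
Write $\|\cdot\|$ for the norm in $L^2([0,t_1]\times\R)$. From \eqref{mono} and \eqref{da} we deduce
\begin{equation}\label{LC bounds}
\sup_{a\geq0}\|(\zeta_a\psi)'\|<\infty\qtq{and}\int_0^\infty\|\zeta_a\psi\|^2\,da<\infty .
\end{equation}

Now let $\psi_1,\psi_2$ be the entries of the first row of $\Phi$. Since $\det\Phi=1$,
\[
\zeta_a^2=(\zeta_a\psi_1)(\zeta_a\psi_2)'-(\zeta_a\psi_1)'(\zeta_a\psi_2).
\]
Integrating over $[0,t_1]\times\R$ and using the first bound in \eqref{LC bounds}, we get $t_1\les\|\zeta_a\psi_1\|+\|\zeta_a\psi_2\|$ uniformly for $a\geq0$. This contradicts the second bound.
\end{proof}

Next we determine the size of Weyl solutions at high energy. The estimate involves $q$ only near the point of observation.

\begin{lemma}\label{L:asy}
Fix $x_0\in\R$ and $\vartheta\in(0,\frac\pi2)$. Let $z=k^2$, where $\arg k=\vartheta$ and $|k|$ is sufficiently large. Suppose that $\psi$ is a right {\rm(}upper sign{\rm)} or left {\rm(}lower sign{\rm)} Weyl solution at every time in $[0,T]$. Then $p=\psi^{[1]}/\psi$ satisfies $p(t,x_0)=\pm ik+O(1)$, and
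\begin{equation}\label{asy}
\log|\psi(t,x_0)|-\log|\psi(0,x_0)|=\pm t\Re(4ik^3)+O(1).
\end{equation}
The errors are uniform in $t$, $|k|$, and $\psi$.
\end{lemma}

\begin{proof}
To lighten the notation, take $x_0=0$. We first treat right Weyl solutions, working at a fixed time. Here $\Im p>0$ and
\begin{equation}\label{riccati}
p'=-k^2-(p+Q)^2 .
\end{equation}
Since $|p+ik|\geq\Re k=|k|\cos\vartheta$, we have $|k|+|p|\les|p+ik|$. Hence the function $r=(p-ik)/(p+ik)$ is bounded, and on $[-3,3]$ it satisfies
\[
r'=-2ikr-2ik\,\frac{2pQ+Q^2}{(p+ik)^2}=-2ikr+O(1).
\]
Solving this from $x=3$ towards the left gives
\[
|r(x)|\les e^{-2(3-x)\Im k}+\int_x^3e^{-2(y-x)\Im k}\,dy\les|k|^{-1}\qtq{for}|x|\leq2 .
\]
Thus $p-ik=2ikr/(1-r)$ is $O(1)$ on $[-2,2]$, and so is $v=\psi'/\psi-ik=p+Q-ik$.

At times when $q(t)\in L^2_\loc$, the function $v$ solves
\begin{equation}\label{v eq}
v'+(2ik+v)v=q .
\end{equation}
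For $|k|$ large, $\Re(2ik+v)\leq-\Im k$ on $[-2,2]$. Solving \eqref{v eq} from $x=2$ towards the left, we obtain
\[
|v(x)|\les e^{-\Im k}+\int_x^2e^{-(y-x)\Im k}|q(y)|\,dy\qtq{for}|x|\leq1 .
\]
With Young's inequality, we arrive at
\begin{equation}\label{v bounds}
\|v\|_{L^\infty(-2,2)}\les1\qtq{and}\|v\|_{L^2(-1,1)}\les|k|^{-1}\bigl(1+\|q(t)\|_{L^2(-2,2)}\bigr).
\end{equation}

We now turn to the time dependence. By \eqref{pairing} and \eqref{v eq},
\begin{align*}
\jb{\partial_t\psi,\varphi/\psi}&=\int q\varphi'+(2q+4k^2)(ik+v)\varphi\,dx\\
&=4ik^3+\int(q-2ikv)\varphi'+(2ikv^2+2qv)\varphi\,dx .
\end{align*}
By \eqref{v bounds}, the last integral is $O(1+\|q(t)\|_{L^2(-2,2)})$, which is integrable in time. Furthermore, the first bound in \eqref{v bounds} gives
\[
\log|\psi(t,x)|=\log|\psi(t,0)|+x\Re(ik)+O(1)\qtq{for}|x|\leq1\text{ and all }t.
\]
Inserting these facts into \eqref{chain2} yields \eqref{asy}.

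For a left Weyl solution, apply the fixed-time estimates to $\psi(t,-x)$, which solves the Schr\"odinger equation associated to $-Q(t,-x)$. This gives $p=-ik+O(1)$ and \eqref{v bounds} for $v=\psi'/\psi+ik$. The time dependence is then treated as above, with $k$ replaced by $-k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:forward}]
Let $\Phi_1$ and $\Phi_2$ be given by Proposition~\ref{P:lax}. Since $Q_1(0)=Q_2(0)$, these matrices coincide at $t=0$.

Let $\Im z>0$. Choose $\xi_-\in\C^2$ corresponding to a left Weyl solution at time $0$. By Lemma~\ref{L:weyl}(ii), it gives a left Weyl solution at all times, for both $q_1$ and $q_2$. Next, for each $j\in\{1,2\}$, choose a vector corresponding to a right Weyl solution for $q_j$ at time $T$. By Lemma~\ref{L:weyl}(ii), it gives a right Weyl solution for $q_j$ at all times, including time $0$. By Lemma~\ref{L:weyl}(iii) the two vectors are proportional, and so we may take both equal to one vector $\xi_+$. Let $\psi_{j,\pm}$ denote the first component of $\Phi_j\xi_\pm$. At $t=0$ we drop the index $j$.

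Fix $(t,x_0)\in[0,T]\times\R$. Let $F(z)$ be the determinant of the matrix whose rows are the first rows of $\Phi_1(t,x_0;z)$ and $\Phi_2(t,x_0;z)$. Then $F$ is entire, $F(\bar z)=\overline{F(z)}$, and $|F(z)|\leq\exp(C\jb{z}^3)$. For $\Im z>0$,
\begin{equation}\label{F}
F(z)\det(\xi_+,\xi_-)=\bigl[\psi_{1,+}\psi_{2,-}-\psi_{1,-}\psi_{2,+}\bigr](t,x_0).
\end{equation}
On the other hand, since $\det\Phi_j=1$,
\[
\det(\xi_+,\xi_-)=\bigl[\psi_+\psi_-(p_--p_+)\bigr](0,x_0).
\]

Send $z=k^2\to\infty$ along a ray in the open upper half-plane and apply Lemma~\ref{L:asy}. The terms $\pm t\Re(4ik^3)$ cancel in each product in \eqref{F}, so that both products are $O(|\psi_+\psi_-|(0,x_0))$. Also, $|p_--p_+|\geq|k|$ at $(0,x_0)$. Hence $F(z)=O(|k|^{-1})$.

By conjugation, $F$ tends to zero along every nonreal ray. The rays $\arg z=(2n+1)\pi/8$ cut the plane into sectors of opening $\pi/4$, and $F$ has order at most $3$. By the Phragm\'en--Lindel\"of principle $F$ is bounded, and so $F\equiv0$.

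Now fix $z=i$. As $x_0$ was arbitrary, \eqref{F} shows that $\psi_{1,+}/\psi_{1,-}=\psi_{2,+}/\psi_{2,-}$ for all $x$. The $x$-derivative of $\psi_{j,+}/\psi_{j,-}$ is $-\det(\xi_+,\xi_-)/\psi_{j,-}^2$. The determinant is nonzero, because no Lax solution is both a right and a left Weyl solution at the same time. Therefore $\psi_{1,-}^2=\psi_{2,-}^2$, and $m=\psi_{j,-}'/\psi_{j,-}$ does not depend on $j$. By \eqref{riccati}, we have $q_j(t)=m'+m^2+z$ as distributions. Thus $q_1(t)=q_2(t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:open}]
Since $I$ is open, $q_1$ is a tame solution on $[t_0-\delta,t_0]$ for some $\delta>0$. By Proposition~\ref{P:LP}, $q_1(t_0)$ is limit point at $+\infty$. Theorem~\ref{T:forward} then gives $q_1(t)=q_2(t)$ for all $t\geq t_0$ in $I$. Earlier times are handled by the symmetry $q(t,x)\mapsto q(-t,-x)$.
\end{proof}

\section{A counter-example with smooth data}

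Here we prove Theorem~\ref{T:LC}. The tool is the Marchenko equation, used as in \cite{CK,Poppe,ZS} to convert solutions of the Airy equation into solutions of \eqref{kdv}. We include a short proof of the version we need.

Let $f$ be a smooth real solution of $\partial_tf=-8f'''$ on $[0,\infty)\times\R$. Assume that $f$ and all its derivatives decay faster than any power as $x\to-\infty$, locally uniformly in $t$. For each $(t,x)$, define
\[
h(y)=f(t,2x-y)\qtq{and}(Hv)(y)=\int_0^\infty h(y+s)v(s)\,ds\qtq{on}L^2(0,\infty).
\]
We call $f$ \emph{admissible} if $1+H$ is invertible for all $(t,x)$. In that case we put
\[
b=-(1+H)^{-1}h\qtq{and}u(t,x)=b(0).
\]

\begin{lemma}\label{L:march}
If $f$ is admissible, then $q=2u'$ is a smooth solution of \eqref{kdv} on $[0,\infty)\times\R$. If two admissible functions $f_1,f_2$ give the same $q(t)$ at some time $t$, then $f_1(t,x)=f_2(t,x)$ for all sufficiently negative $x$.
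\end{lemma}

\begin{proof}
In every Sobolev space over $(0,\infty)$, the function $h$ depends smoothly on $(t,x)$. The same is true of $H$, as an operator from $L^2$ to that space, and hence of $b=-h-Hb$.

Write $D=\partial_y$. We have
\[
h'=-2Dh,\qquad H'=-2DH,\qquad\partial_th=8D^3h,\qquad\partial_tH=8D^3H,
\]
and integration by parts gives $HDv=-DHv-v(0)h$. Differentiating $(1+H)b=-h$ repeatedly, and using each line to simplify those that follow, we find
\begin{align}
(1+H)b'&=-2Db,\label{b1}\\
(1+H)b''&=-4Db'-4D^2b,\label{b2}\\
(1+H)b'''&=-6Db''-12D^2b'-8D^3b,\label{b3}\\
(1+H)\partial_tb&=8D^3b,\label{b4}\\
(1+H)Db'&=2Db'+2D^2b-u'h.\label{b5}
\end{align}
By \eqref{b2} and \eqref{b5}, we have $(1+H)(b''+2Db')=-qh$, so that $b''+2Db'=qb$. Then \eqref{b3}, \eqref{b4}, and \eqref{b1} give
\[
(1+H)(\partial_tb+b''')=-6qDb=3q(1+H)b'.
\]
Thus $\partial_tb+b'''=3qb'$. Setting $y=0$ and applying $2\partial_x$ yields \eqref{kdv}.

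For the second claim, choose $x_0$ so that $\|h_j\|_{L^1}\leq\frac18$ for $x\leq x_0$ and $j=1,2$. Then $H_j$ has norm at most $\frac18$ on $L^1$, $L^2$, and $L^\infty$. In particular, $\|b_j\|_{L^1}\leq\frac17$ and $u_j\to0$ as $x\to-\infty$. Hence $u_1=u_2$ at time $t$.

Let $\delta=\sup_{x\leq2x_0}|f_1(t,x)-f_2(t,x)|$. For $x\leq x_0$, the right-hand side of
\[
(b_1-b_2)+(h_1-h_2)=-H_1(b_1-b_2)-(H_1-H_2)b_2
\]
is bounded by $\frac18\|b_1-b_2\|_{L^\infty}+\frac17\delta$. It follows first that $\|b_1-b_2\|_{L^\infty}\leq2\delta$, and then that this right-hand side is at most $\delta/2$. Setting $y=0$ gives $|f_1-f_2|(t,2x)\leq\delta/2$ for all $x\leq x_0$. Therefore $\delta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:LC}]
Choose $\nu\in(1,2)$ with $\frac{2}{\nu-1}\leq2+\eps$. For $\kappa\neq0$ in the closed first quadrant, define
\[
a(\kappa)=\exp\bigl\{-(e^{-i\pi/4}\kappa)^\nu-(e^{-i\pi/4}\kappa)^{-1}\bigr\}.
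\]
With $c=\cos(\nu\pi/4)>0$, we have $|a(\kappa)|\leq\exp\{-c|\kappa|^\nu-c|\kappa|^{-1}\}$. By Cauchy's theorem, the functions
\[
g(t,x)=\Re\int_0^\infty e^{\kappa x-8\kappa^3t}a(\kappa)\,d\kappa\qtq{and}r(t,x)=\Re\int_0^\infty e^{ikx+8ik^3t}\,ia(ik)\,dk
\]
agree at $t=0$. Note that $r(t,\cdot)$ is a nonzero Schwartz function for each $t$. For $0\leq\lambda\leq\frac14$, let
\[
f^\lambda(t,x)=\int_0^\infty e^{\kappa x-8\kappa^3t}|a(\kappa)|\,d\kappa-\lambda g(t,x)+\lambda r(t,x).
\]
This is a smooth solution of $\partial_tf=-8f'''$ for $t\geq0$, with the required decay as $x\to-\infty$. Its initial value does not depend on $\lambda$.

Let us check that $f^\lambda$ is admissible. For real $v\in L^2(0,\infty)$ write $\tilde v(\kappa)=\int_0^\infty e^{-\kappa y}v(y)\,dy$. Then
\[
\jb{v,Hv}=\int_0^\infty e^{2\kappa x-8\kappa^3t}\bigl(|a|-\lambda\Re a\bigr)\tilde v(\kappa)^2\,d\kappa+\lambda\Re\int_0^\infty e^{2ikx+8ik^3t}\,ia(ik)\,\tilde v(ik)^2\,dk .
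\]
The first term is non-negative. By Plancherel, the second is at most $\pi\lambda\|v\|_{L^2}^2$ in size. Thus $1+H\geq1-\frac\pi4>0$. Lemma~\ref{L:march} now provides smooth solutions $q^\lambda$, all with the same initial data $q_0$.

Suppose two of these agree at a time $t>0$. By Lemma~\ref{L:march}, $g(t,x)=r(t,x)$ for all sufficiently negative $x$. Both sides extend to entire functions of $x$, and so they coincide. Now $g(t,\cdot)$ has order at most $\frac32$ and is bounded for $\Re x\leq0$, while $r(t,\cdot)$ is bounded on $\R$. Applying the Phragm\'en--Lindel\"of principle in the first and fourth quadrants, we see that this entire function is bounded, hence constant. That is impossible for a nonzero Schwartz function.

It remains to estimate $q_0$. We adapt the familiar bound for reflectionless potentials; cf.\ \cite{Marchenko}. Set $t=0$, fix $x$, and write $d\mu(\kappa)=e^{2\kappa x}|a(\kappa)|\,d\kappa$ and $\omega=1+\tilde b$. The equation $(1+H)b=-h$ gives
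\begin{equation}\label{omega}
b(y)=-\int e^{-\kappa y}\omega(\kappa)\,d\mu(\kappa)\qtq{and}\omega(\kappa)+\int\frac{\omega(\eta)}{\kappa+\eta}\,d\mu(\eta)=1\quad\text{for }\kappa>0.
\end{equation}
All integrals here and below converge absolutely, since $|\omega(\kappa)|\leq1+\kappa^{-1/2}\|b\|_{L^2}$ and $\mu$ decays rapidly at both $0$ and $\infty$.

By \eqref{b1}, we have $\jb{h,b'}=-\jb{b,(1+H)b'}=2\jb{b,Db}=-u^2$. Evaluating \eqref{b1} at $y=0$ therefore gives
\[
u'=u^2-2(Db)(0)=u^2-2\int\kappa\omega\,d\mu.
\]
Next, integrate the second equation in \eqref{omega} against $\kappa\omega\,d\mu$ and symmetrize the double integral. This gives $\int\kappa\omega\,d\mu=\int\kappa\omega^2\,d\mu+\frac12u^2$. Consequently,
\begin{equation}\label{trace}
q_0(x)=-4\int\kappa\,\omega(\kappa)^2\,d\mu(\kappa)\leq0 .
\end{equation}

Now integrate the same equation against $(\kappa+\ell)^{-1}\omega\,d\mu$, with $\ell>0$. After symmetrization, the kernel of the double integral is
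\[
\frac{1}{(\kappa+\ell)(\eta+\ell)}\Bigl[\frac12+\frac{\ell}{\kappa+\eta}\Bigr].
\]
Since $(\kappa+\eta)^{-1}$ is a positive semi-definite kernel and $\int(\kappa+\ell)^{-1}\omega\,d\mu=1-\omega(\ell)$, we obtain
\[
\int\frac{\omega^2}{\kappa+\ell}\,d\mu\leq\bigl[1-\omega(\ell)\bigr]-\tfrac12\bigl[1-\omega(\ell)\bigr]^2=\tfrac12\bigl[1-\omega(\ell)^2\bigr].
\]
Hence $|\omega|\leq1$ and, sending $\ell\to0$, also $\int\kappa^{-1}\omega^2\,d\mu\leq\frac12$. Splitting the integral in \eqref{trace} at $\kappa_0=(4\jb{x}/c)^{1/(\nu-1)}$, we conclude that
\[
|q_0(x)|\leq2\kappa_0^2+4\int_{\kappa_0}^\infty\kappa e^{-c\kappa^\nu/2}\,d\kappa\les\jb{x}^{\frac{2}{\nu-1}}\leq\jb{x}^{2+\eps}.\qedhere
\]
\end{proof}

\section{The need for a bounded primitive}

We prove Theorem~\ref{T:wild} by convex integration, in the sense of De Lellis and Sz\'ekelyhidi \cite{DS}. Let $\Omega=(0,T)\times\R$ and
\[
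\RR[Q]=\partial_tQ+Q'''-3(Q')^2 .
\]
If $\RR[Q]=0$, then $Q'$ solves \eqref{kdv}. We start from a function with $\RR[Q]>0$ and repeatedly add waves whose squared derivatives absorb a fixed fraction of this defect.

The difficulty is to keep the defect positive. A wave of frequency $\lambda$ travels at speed $\sim\lambda^2$, so it must be created and then removed within time $\lambda^{-2}$. We therefore concentrate the defect into short time windows, an idea taken from Cheskidov and Luo \cite{ChL}. Even so, the forcing needed to produce a single wave is too large compared with what the wave absorbs. The remedy is to use many waves at once and to complete their forcing terms to a Riesz product (see \cite[Ch.~V, \S7]{Zygmund}), which is non-negative. The terms added in this completion are non-resonant and so cost almost nothing.

\begin{proposition}\label{P:step}
Let $Q\in C^\infty(\Omega)$ and suppose that $R=\RR[Q]$ is strictly positive and integrable on $\Omega$. Given $\delta>0$ and $p_0<\infty$, there is $V\in C_c^\infty(\Omega)$ such that $\RR[Q+V]>0$ on $\Omega$ and
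\begin{gather*}
\iint\RR[Q+V]\leq\tfrac{11}{12}\iint R,\qquad\iint(V')^2\leq\iint R,\\
\sup_t\|V(t)\|_{L^p}\leq\delta\qtq{for}1\leq p\leq p_0.
\end{gather*}
\end{proposition}

\begin{proof}
Multiplying $R/2$ and $\sqrt R/2$ by nested cutoffs, we obtain $\rho,\chi\in C_c^\infty(\Omega)$ and $c_0>0$ with
\[
0\leq\rho\leq\tfrac12R,\qquad\chi^2\leq\tfrac12\rho,\qquad\rho\geq c_0\text{ on }\supp\chi,\qquad\iint\chi^2\geq\tfrac15\iint R .
\]
Fix also $\beta,\gamma\in C_c^\infty(0,1)$ with
\[
\beta\geq0,\qquad0\leq\gamma\leq1,\qquad\beta=1\text{ on }\supp\gamma,\qquad\int\beta=1,\qquad\int\gamma^2=\tfrac12.
\]

There are three parameters, chosen in this order: a small $\eta>0$, a large integer $J$, and a large frequency $\lambda$. We set
\[
h=\frac{2}{3\eta^2J}\qtq{and}\alpha=\eta h,\qtq{so that}\tfrac32J\alpha^2=h\qtq{and}J\alpha=\frac{2}{3\eta}.
\]
Constants denoted by $C$ are independent of $J$ and $\lambda$. Those implicit in $O(\cdot)$ may depend on everything except $\lambda$.

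\medskip
\noindent\textbf{Step 1: Concentration in time.} For $\lambda^2h>1$, define the $h$-periodic functions
\[
B(t)=h\lambda^2\sum_{m\in\Z}\beta\bigl(\lambda^2(t-mh)\bigr),\qquad\Gamma(t)=\sum_{m\in\Z}\gamma\bigl(\lambda^2(t-mh)\bigr),\qquad b(t)=\int_0^t(B-1).
\]
As $B\geq0$ has mean one, $|b|\leq h$. With $Z=b\rho$, we have
\[
\RR[Q+Z]=R+\rho(B-1)+b\bigl(\partial_t\rho+\rho'''-6Q'\rho'\bigr)-3b^2(\rho')^2 .
\]
The last two terms are supported in $\supp\rho$, where $R$ is bounded away from zero, and they are at most $Ch$ in size. Thus for $J$ large,
\begin{equation}\label{step1}
\RR[Q+Z]\geq\rho B+\tfrac14R\qtq{on}\Omega .
\end{equation}

Let $K=\{(t,x)\in\supp\chi:t\in\supp\Gamma\}$. This set has measure $O(\lambda^{-2})$. On $K$ we have $B=h\lambda^2$ and $\rho\geq c_0$.

\medskip
\noindent\textbf{Step 2: The waves.} For $n\in\Z^J$ with $2\leq\sum|n_j|\leq J$, consider the polynomial
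\[
\omega_n(k)=\sum_jn_jk_j^3-\Bigl(\sum_jn_jk_j\Bigr)^3 .
\]
It is not identically zero. Indeed, if $n_j$ and $n_l$ are nonzero with $j\neq l$, then $k_j^2k_l$ has a nonzero coefficient. If only $n_j$ is nonzero, then $k_j^3$ has coefficient $n_j-n_j^3\neq0$. We may therefore fix distinct $k_1,\dots,k_J\in[1,2]$ for which all these $\omega_n$ are nonzero. Put
\[
\phi_j=\lambda k_jx+\lambda^3k_j^3t .
\]

By an \emph{amplitude} we mean a smooth real function $A$, supported in $K$, with $\partial_t^i\partial_x^lA=O(\lambda^{2i})$ for all $i,l\geq0$. Amplitudes are preserved by products and by the operators $\partial_x$ and $\lambda^{-2}\partial_t$. For any amplitude $A$ and any phase $\phi=\lambda\xi x+\lambda^3\tau t$,
\begin{equation}\label{symbol}
(\partial_t+\partial_x^3)(Ae^{i\phi})=\bigl[i\lambda^3(\tau-\xi^3)A+\partial_tA-3\lambda^2\xi^2A'+O(\lambda)\bigr]e^{i\phi}.
\end{equation}

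Using the amplitude $a=\alpha\chi\Gamma$, we define
\[
W=a\sum_{j=1}^Jk_j^{-1}\cos\phi_j\qtq{and}\Sigma=\sum_{j=1}^J\sin\phi_j .
\]
By \eqref{symbol},
\begin{equation}\label{W}
(\partial_t+\partial_x^3)W=\lambda^2\sum_jg_j\cos\phi_j+O(\lambda)\qtq{and}W'=-\lambda a\Sigma+O(1),
\end{equation}
where $g_j=k_j^{-1}(\lambda^{-2}\partial_ta-3k_j^2a')$. These are amplitudes, and $|g_j|\leq C_1\alpha$ with $C_1$ depending only on $\chi$ and $\gamma$. We now fix $\eta$ so that $C_1\eta\leq c_0/4$, and we put $\sigma=c_0h/4$. Then $|g_j|\leq\sigma$, and so
\[
\Pi=\prod_{j=1}^J\bigl(1+\sigma^{-1}g_j\cos\phi_j\bigr)\geq0 .
\]

\medskip
\noindent\textbf{Step 3: The corrector.} Expanding the product and the square, we may write
\[
G:=\sigma(\Pi-1)-\sum_jg_j\cos\phi_j+3a^2\bigl(\Sigma^2-\tfrac J2\bigr)=\sum_nA_n\cos(n\cdot\phi).
\]
Here each $A_n$ is an amplitude, $n\cdot\phi=\sum n_j\phi_j$, and only indices with $2\leq\sum|n_j|\leq J$ occur. Define
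\[
X=\sum_n\frac{A_n}{\lambda\,\omega_n}\sin(n\cdot\phi).
\]
Then $X=O(\lambda^{-1})$ and $X'=O(1)$. By \eqref{symbol}, we also have
\begin{equation}\label{X}
(\partial_t+\partial_x^3)X=\lambda^2G+O(\lambda).
\end{equation}
Our perturbation is $V=Z+W+X$, which is supported in $\supp\rho$.

\medskip
\noindent\textbf{Step 4: Positivity.} Outside $K$, the functions $W$ and $X$ vanish identically, and so $\RR[Q+V]>0$ by \eqref{step1}. On $K$ we have $(Q+Z)'=O(1)$. Thus \eqref{W} and \eqref{X} give
\begin{align*}
\RR[Q+V]&=\RR[Q+Z]+\lambda^2\Bigl[\sum_jg_j\cos\phi_j+G-3a^2\Sigma^2\Bigr]+O(\lambda)\\
&=\RR[Q+Z]+\lambda^2\bigl[\sigma(\Pi-1)-h\chi^2\Gamma^2\bigr]+O(\lambda).
\end{align*}
Using \eqref{step1}, $\Pi\geq0$, and $\chi^2\leq\rho/2$, we deduce that on $K$,
\[
\RR[Q+V]\geq\lambda^2\bigl[h\rho-\sigma-\tfrac12h\rho\bigr]+O(\lambda)\geq\tfrac14c_0h\lambda^2+O(\lambda).
\]
This is positive when $\lambda$ is large.

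\medskip
\noindent\textbf{Step 5: The size of $V$.} In this step, limits are taken by sending first $\lambda\to\infty$ and then $J\to\infty$.

The numbers $2k_j$ and $k_j\pm k_l$, for $j\neq l$, are nonzero. Integrating by parts in $x$ in the oscillatory terms, we find
\[
\sup_t\int W^2\,dx\leq CJ\alpha^2+O(\lambda^{-1})\leq Ch+O(\lambda^{-1}).
\]
Moreover, $|W|\leq CJ\alpha\leq C$ and $|Z+X|\leq Ch+O(\lambda^{-1})$. Thus $V$ stays bounded, is supported in a fixed compact set, and tends to zero in $L^\infty_tL^2_x$. By H\"older's inequality, it tends to zero in $L^\infty_tL^p_x$, uniformly for $1\leq p\leq p_0$.

Since $K$ has measure $O(\lambda^{-2})$, we have $\|V'+\lambda a\Sigma\|_{L^2(\Omega)}\leq Ch+O(\lambda^{-1})$. Integrating by parts in $x$ as before,
\[
3\lambda^2\iint a^2\Sigma^2=h\lambda^2\iint\chi^2\Gamma^2+O(\lambda^{-1})=\frac h2\sum_m\int\chi(mh,x)^2\,dx+O(\lambda^{-1}).
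\]
The main term is a Riemann sum. Hence $3\iint(V')^2\to\frac12\iint\chi^2$, and this limit lies between $\frac1{10}\iint R$ and $\frac18\iint R$. Finally, as $V$ has compact support,
\[
\iint\RR[Q+V]=\iint R+6\iint Q''V-3\iint(V')^2,
\]
and the middle term tends to zero. All the claims follow by taking $J$ large and then $\lambda$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:wild}]
Take $T=\frac1{10}$ and $Q_0(t,x)=t\sech x$. We have $|\sech'''|\leq5\sech$ and $(\sech')^2\leq\sech$. Therefore $\RR[Q_0]$ is integrable on $\Omega$ and
\[
\RR[Q_0]\geq(1-5t-3t^2)\sech x>0 .
\]
Define $Q_{n+1}=Q_n+V_n$ inductively, by applying Proposition~\ref{P:step} to $Q_n$ with $\delta=2^{-n}$ and $p_0=n+2$. Then
\[
\|\RR[Q_n]\|_{L^1(\Omega)}+\|V_n'\|_{L^2(\Omega)}^2\les\bigl(\tfrac{11}{12}\bigr)^n .
\]
Thus $Q_n$ converges to some $Q$ in $C([0,T];L^p(\R))$ for every $1\leq p<\infty$, while $Q_n'$ converges to $q=Q'$ in $L^2(\Omega)$.

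For $\theta\in C_c^\infty(\R)$ and $s,t\in[0,T]$,
\[
\jb{Q_n(t)-Q_n(s),\theta}=\int_s^t\!\!\int\bigl(3(Q_n')^2+\RR[Q_n]\bigr)\theta-Q_n'\theta''\,dx\,d\tau .
\]
Letting $n\to\infty$ gives \eqref{pkdv}, and replacing $\theta$ by $\theta'$ gives \eqref{dsol}. Each $V_n$ vanishes near $t=0$ and near $t=T$, so $Q(0)=0$ and $Q(T)=T\sech x$. Extending $Q$ by zero to negative times completes the proof.
\end{proof}

\end{document}
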